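\documentclass[11pt]{amsart}
\usepackage{latexsym,amsmath,amsfonts,amssymb}

\newcommand{\Sg}{\Sigma}
\newcommand{\Y}{\Sigma\times S^1}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\bd}{\partial}
\newcommand{\x}{\times}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bc}{\bar c}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

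\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Continuous quasimorphisms on surfaces of higher genus]{Quasimorphisms
continuous in both the Hofer and the $C^0$ topology for surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Key words: quasimorphisms, Hofer metric, area-preserving homeomorphisms,
surface bundles, holomorphic curves. \\
Mathematics Subject Classification. Primary: 53D22. Secondary: 57K43, 57S05.}

\begin{document}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{abstract}
We prove that the Hamiltonian group of a closed surface $\Sg$ of genus $g\geq 2$
carries an infinite dimensional space of homogeneous quasimorphisms which are
both $C^0$-continuous and Lipschitz for the Hofer metric. This settles the
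higher genus case of a question asked by Entov, Polterovich and Py for the
sphere. The quasimorphisms extend to all homeomorphisms of $\Sg$ preserving area
and orientation. The proof splits Taubes' canonical curve of a surface bundle
along copies of $\Y$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

The subject of this paper is the existence of quasimorphisms on the Hamiltonian
group of a surface which are compatible with both the Hofer metric and the $C^0$
topology. The Calabi quasimorphism of the sphere~\cite{EP} is Hofer Lipschitz
but not $C^0$-continuous, and Entov, Polterovich and Py~\cite[section 5]{EPP}
asked whether the sphere has one with both properties. Kawamoto~\cite{Ka}
stated the question for closed symplectic manifolds and gave examples on some
quadrics. For the sphere, Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and
Smith~\cite{CHMSS} obtained an infinite dimensional space of examples from link
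spectral invariants (see also~\cite{PS}).

In positive genus many quasimorphisms are known~\cite{GG}~\cite{Py}, and many are
$C^0$-continuous~\cite{EPP}~\cite{BM}~\cite{BHW}. However, Khanevsky~\cite{Kh}
proved that those of Polterovich, and a large class of those of Gambaudo and
Ghys, are discontinuous in the Hofer metric. Link spectral invariants are Hofer
Lipschitz in any genus, but Mak and Trifa~\cite{MT} showed that in positive
genus they satisfy the quasimorphism inequality only locally. We know of no
earlier non-zero homogeneous quasimorphism with both continuity properties on a
closed surface of genus at least two.

We need some notation to state the results. Let $(\Sg,\om)$ be a closed
connected surface of genus $g\geq 2$ with an area form of total area $1$. Write
$\Symp(\Sg)$ for the group of all diffeomorphisms preserving $\om$,
$\Symp_0(\Sg)$ for its identity component, and $\Ham(\Sg)$ for the Hamiltonian
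subgroup, which is the kernel of the flux homomorphism
$\Symp_0(\Sg)\to H^1(\Sg;\RR)$. The Hofer norm of $\psi\in\Ham(\Sg)$ is
$$
 \|\psi\|=\inf_H\int_0^1(\max H_t-\min H_t)\,dt,
$$
where $H$ runs over the Hamiltonians generating $\psi$. For a smooth closed disc
$D\subset\Sg$, let $\Ham(D)$ be the group of time-one maps of Hamiltonians
supported in the interior of $D$. We call $D$ {\em small\/} if its area is less
than $1/(2g-1)$.

A real function $\nu$ on a group is a quasimorphism if its defect
$\sup|\nu(xy)-\nu(x)-\nu(y)|$ is finite. It is homogeneous if
$\nu(x^m)=m\nu(x)$ for all $m\in\ZZ$. In that case it is invariant under
conjugation, and it vanishes on any subgroup on which it is bounded
(see~\cite[section 2.2]{Ca}).

\begin{defn}
\label{def:Q}
Let $\cQ$ be the space of homogeneous quasimorphisms $\nu:\Symp(\Sg)\to\RR$ such
that
\begin{itemize}
\item $\nu$ is {\em Hofer Lipschitz\/}, i.e.\ there is a constant $\Lambda$ with
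 $|\nu(\psi f)-\nu(f)|\leq\Lambda\|\psi\|$ for all $\psi\in\Ham(\Sg)$ and
 $f\in\Symp(\Sg)$.
\item $\nu$ vanishes on $\Ham(D)$ for every small disc $D$.
\end{itemize}
\end{defn}

Our main result is the following. It is proved in section~\ref{sec:6}, together
with its two corollaries.

\begin{thm}
\label{thm:main}
Let $g\geq 2$. The restrictions to $\Ham(\Sg)$ of the elements of $\cQ$ are
$C^0$-continuous and form an infinite dimensional vector space. In particular,
$\Ham(\Sg)$ has infinitely many linearly independent homogeneous quasimorphisms
which are both $C^0$-continuous and Hofer Lipschitz.
\end{thm}

\begin{cor}
\label{cor:homeo}
The group of homeomorphisms of $\Sg$ preserving area and orientation has
infinitely many continuous homogeneous quasimorphisms whose restrictions to
$\Ham(\Sg)$ are Hofer Lipschitz and linearly independent.
\end{cor}

\begin{cor}
\label{cor:length}
There exist $\psi\in\Ham(\Sg)$ and $\delta>0$ with the following property. If
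$\psi^m$ is a product, in any order, of $l_1$ commutators of $\Symp(\Sg)$, $l_2$
Hamiltonian diffeomorphisms of small discs and one Hamiltonian diffeomorphism of
Hofer norm $R$, then $l_1+l_2+R\geq\delta m$.
\end{cor}

We obtain the quasimorphisms by duality from a lower bound for a word length, so
we do not give a formula for them. For $R>0$, let $\cS_R\subset\Symp(\Sg)$
consist of all commutators, the elements of $\Ham(D)$ for all small discs $D$,
and all Hamiltonian diffeomorphisms of Hofer norm less than $R$. This set
contains the identity and is closed under inversion and conjugation. In
section~\ref{sec:3} we define elements $\phi_N\in\Symp_0(\Sg)$, depending on an
integer $k$ and a large parameter $N$, by a fast flow whose $2g-2$ saddles turn
slowly around one another. Section~\ref{sec:5} contains the proof of

\begin{thm}
\label{thm:length}
Fix $k$ sufficiently large in terms of $g$. Then for all sufficiently large $N$
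and all $m\geq 1$, the element $\phi_N^m$ is not a product of $5m$ elements of
$\cS_R$, where $R=N^{3/4}$.
\end{thm}

The argument runs as follows. A factorisation of $\phi_N^m$ gives a surface
bundle bounded by $m$ copies of $\Y$. We close it up with the filling of
section~\ref{sec:4} and split a holomorphic representative of the canonical
class along these hypersurfaces. An area estimate forces most of the limiting
orbits to follow the saddles. Their braiding then violates an index inequality
unless the base has large genus. The hypothesis $g\geq2$ ensures that the
canonical curve has positive degree over the base, and the method says nothing
about the torus.

Taubes' theorems were used to bound commutator lengths in mapping class groups by
Endo and Kotschick~\cite{EK}, and holomorphic sections of fibrations were used
for the same purpose in Hamiltonian groups by Entov~\cite{En}. The index
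inequalities that we need are due to Hutchings~\cite{H1}~\cite{H2}, and the
duality is a variant of that of Bavard~\cite{Ba}.

\section{Review of holomorphic curves in surface bundles}
\label{sec:2}

Throughout the paper we put $n=2g-2$.

\subsection{Fibrations and canonical curves}
\label{subsec:2.1}

By a {\em fibration\/} over a compact connected oriented surface $B$ we mean a
$\Sg$-bundle $\pi:E\to B$ with a closed $2$-form $\Om$ which restricts to an area
form of total area $1$ on each fibre $F$. The $\Om$-orthogonal complement of the
fibres is a connection with holonomy in $\Symp(\Sg)$. The restriction of $\Om$ to
the horizontal plane at $x$ is a $2$-form on $T_{\pi(x)}B$. For $U\subset B$, let
$\curv(U)$ be the integral over $U$ of the maximum of its absolute value along
the fibre. The fibration is flat over $U$ if $\curv(U)=0$. Any homomorphism
$\pi_1(B)\to\Symp(\Sg)$ defines a flat fibration. All our fibrations are flat
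near $\bd B$, so they may be glued along boundary components with matching
holonomy.

An almost complex structure $J$ on $E$ is {\em fibred\/} if it preserves the
vertical and horizontal planes, is compatible with $\Om$ on the vertical ones,
and covers a positively oriented complex structure on $B$. It is then compatible
with the symplectic form $\Om+\pi^*\om_B$, for any large area form $\om_B$. We
write $K=-c_1(TE)$, so that $K\cdot F=n$, and we identify classes with their
Poincar\'e duals.

A holomorphic {\em current\/} is a finite sum $\cC=\sum d_aC_a$ of distinct
irreducible simple $J$-holomorphic curves with positive integer coefficients.
Each $C_a$ is a fibre or a branched cover of the base. The degree of $\cC$ is
$\cC\cdot F$. The vertical part of $\Om$ is non-negative on complex lines, so a
current of degree $n$ satisfies
\begin{equation}
\label{eqn:area}
 \int_{\cC\cap\pi^{-1}(U)}\Om\;\geq\;-n\curv(U).
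\end{equation}

Let $X$ be an oriented $\Sg$-bundle over a closed oriented surface of genus at
least $2$. Kotschick~\cite{Ko} proved that $2|\sign(X)|\leq\chi(X)$. Hence
\begin{equation}
\label{eqn:K2}
 K^2=2\chi(X)+3\sign(X)\leq\tfrac72\,\chi(X),
\end{equation}
and $2b^+=\chi(X)+\sign(X)+2b_1-2\geq6$. So the following result applies to
every fibration over such a base.

\begin{thm}[Taubes~\cite{T1}~\cite{T2}]
\label{thm:taubes}
Let $X$ be a closed symplectic $4$-manifold with $b^+>1$. For every compatible
almost complex structure, $K$ is represented by a holomorphic current.
\end{thm}

\subsection{The index of a current}
\label{subsec:2.2}

Suppose now that each boundary component of $E$ is a copy of a mapping torus
$Y\to S^1=\RR/\ZZ$ whose closed orbits are all non-degenerate. The component is
positive if the coordinate $t\in S^1$ gives the boundary orientation of $B$, and
negative otherwise. We attach cylindrical ends, on which $J$ is translation
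invariant, and consider currents asymptotic to orbit sets. An orbit set is a
finite set of embedded closed orbits with positive multiplicities.

Let $Z$ be a relative homology class with positive end
$\alpha=\{(\alpha_i,m_i)\}$ and negative end $\beta=\{(\beta_j,n_j)\}$, and let
$\tau$ trivialise the vertical bundle along these orbits. The ECH index
of~\cite{H2} is
$$
 I(Z)=c_\tau(Z)+Q_\tau(Z)+\sum_i\sum_{l=1}^{m_i}\CZ_\tau(\alpha_i^l)
 -\sum_j\sum_{l=1}^{n_j}\CZ_\tau(\beta_j^l),
$$
where $c_\tau$ is the relative first Chern number of $TE$ and $Q_\tau$ is the
relative self-intersection number. Let $\rot_\tau(\gamma)\in\RR$ be the rotation
number of the linearised flow along $\gamma$, counted in full turns, so that
$|\CZ_\tau(\gamma^l)-2l\rot_\tau(\gamma)|\leq1$. We put
$$
 \bc(Z)=c_\tau(Z)+\sum_i m_i\rot_\tau(\alpha_i)-\sum_j n_j\rot_\tau(\beta_j),
 \qquad L(Z)=I(Z)+\bc(Z).
$$
These numbers are independent of $\tau$ and additive under gluing. Their
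definition uses the flow on the boundary but not the form $\Om$ in the interior.
For a closed class, $I(Z)=Z^2-K\cdot Z$ and $\bc(Z)=-K\cdot Z$. For any $Z$ and
any $A\in H_2(E)$,
\begin{equation}
\label{eqn:ambig}
 I(Z+A)=I(Z)-K\cdot A+2Z\cdot A+A^2 .
\end{equation}
Thus adding a fibre to a class of degree $n$ raises $I$ by $n$ and lowers $\bc$
by $n$.

The Fredholm index of an irreducible curve $C$ is
$\ind(C)=-\chi(C)+2c_\tau(C)+\sum\pm\CZ_\tau$, where $\chi(C)$ refers to the
punctured domain and the sum runs over the ends. Each end contributes $1$ to
$-\chi(C)$, so
\begin{equation}
\label{eqn:ind}
 \ind(C)\geq2\bc(C)-2 .
\end{equation}

We call $J$ {\em generic\/} if all irreducible simple curves other than fibres
have $\ind\geq0$. On $\RR\x Y$ this holds for a generic translation invariant
complex structure on the vertical bundle~\cite[section 9]{H1}. On $E$ it holds
after adding to $\Om$ a small generic exact form $d\mathbf H$, where $\mathbf H$
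is a $1$-form on $B$, supported in a given disc, with values in functions on the
fibre. This is the usual argument for sections (cf.~\cite[chapter 8]{MS}). It
applies because every curve other than a fibre has injective points over the
disc near which it is a graph. The perturbation does not change the integral
$\Om(Z)$ of $\Om$ over a relative class.

\begin{thm}[{Hutchings~\cite[theorems 4.15 and 5.1, remark 5.5]{H2}}]
\label{thm:hutchings}
A simple curve satisfies $I(C)\geq\ind(C)$. Any two currents satisfy
$$
 I(\cC+\cC')\geq I(\cC)+I(\cC')+2\,\cC\cdot\cC'.
$$
Here the pairing is bilinear, it is non-negative on distinct irreducible simple
curves, and $C\cdot C\geq-1$ if $C$ is irreducible and simple with
$\ind(C)\geq0$.
\end{thm}

\begin{cor}
\label{cor:index}
Let $J$ be generic and let $\cC$ be a current of degree $n$. In the completion
of $E$ we have
$$
 I(\cC)\geq-n^2,\qquad I(\cC)\geq2\bc(\cC)-2n^2 .
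$$
In $\RR\x Y$ we have $I(\cC)\geq0$.
\end{cor}

\begin{proof}
Removing a fibre lowers both $I$ and $I-2\bc$, so we may assume that there are no
fibres. Then $\cC$ is a sum of at most $n$ irreducible simple curves $C_a$,
repetitions being allowed. Theorem~\ref{thm:hutchings} gives
$I(\cC)\geq\sum\ind(C_a)-n(n-1)$. The first two inequalities follow from
$\ind(C_a)\geq0$ and from~\eqref{eqn:ind}, since $\bc$ is additive.

In $\RR\x Y$, replace repeated components which are not trivial cylinders by
distinct translates. This preserves the relative class. The sum of the trivial
cylinders has $I=0$, and theorem~\ref{thm:hutchings} now involves only pairings
of distinct curves.
\end{proof}

The quantity $I-2\bc$ is a version of the index $J_0$ of~\cite[section 6]{H2},
with rotation numbers in place of Conley--Zehnder indices.

\section{Closed orbits of a flow on $\Y$}
\label{sec:3}

Take a convex $4g$-gon in $\CC$ which is symmetric about the origin and has its
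vertices in $\ZZ[i]$. Gluing opposite sides by translations gives a Riemann
surface of genus $g$, which we take as $\Sg$. It carries a holomorphic $1$-form
$\Theta$ with periods in $\ZZ[i]$ and a single zero $p$, of order $n$. The
central symmetry induces an involution $\iota$ which fixes $p$, acts as $-1$ on
$H^1(\Sg;\RR)$ and satisfies $\iota^*\Theta=-\Theta$. Choose a coordinate
$z=x+iy$ at $p$ with $\Theta=z^n\,dz$. Then $\iota(z)=-z$.

Fix a small $\rho>0$ and let $D_j=\{|z|<j\rho\}$, $j=1,2,3$. By Moser's theorem
we may assume that $\om$ is $\iota$-invariant and equal to $dx\wedge dy$ on
$D_3$. A closed $1$-form $\alpha$ generates the vector field $X_\alpha$ with
$\om(X_\alpha,\cdot)=\alpha$. We call $\alpha$ {\em odd\/} if
$\iota^*\alpha=-\alpha$. Put $\theta=\im\Theta$. Then $\Theta(X_\theta)$ is real
and positive away from $p$.

Let $k\geq1$ be an integer and let $\e>0$ be small. Let $\vt:\RR\to\RR$ be a
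smooth function with $\vt'>0$, $\vt(0)=0$ and $\vt(t+1)=\vt(t)+2\pi k$. Set
$$
 u(t)=\e^ne^{i\vt(t)},\qquad W_t(z)=\frac{z^{n+1}}{n+1}-u(t)z .
$$
Choose a radial cut-off function $\kappa$, supported in $D_3$ and equal to $1$
on $D_2$, and define
$$
 h_t=-\kappa\,\im(u(t)z),\qquad\theta_t=\theta+dh_t .
$$
The closed forms $\theta_t$ are odd, and $\theta_t=d\im W_t$ on $D_2$.

The critical points of $W_t$ are $\zeta_j(t)=\e\,e^{i(\vt(t)+2\pi j)/n}$,
$j\in\ZZ/n$. The critical values are $v_j(\vt(t))$, where
$$
 v_j(\vt)=-\frac{n}{n+1}\,\e^{n+1}e^{2\pi ij/n}\,e^{i(n+1)\vt/n}.
$$
Let $T\subset[0,2\pi k]$ be the finite set where $\im v_j=\im v_l$ for some
$j\neq l$. Let $\cG$ be the finite set of functions on $[0,2\pi k]-T$ which, on
each component, have the form $v_{j_1}+\cdots+v_{j_n}$, with repetitions allowed.

\begin{lem}
\label{lem:eta}
If $n\e^{n+1}<\frac12$, we can choose $\vt$ and $\eta>0$ so that
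$$
 \dist\Big(\int_0^1\im G(\vt(t))\,dt,\;\ZZ\Big)\geq2\eta
$$
for every $G\in\cG$ which is not identically zero.
\end{lem}

\begin{proof}
On each component, $G$ is a constant multiple of $e^{i(n+1)\vt/n}$. So if
$G\neq0$ then $\im G$ is non-zero on some interval. The integral is therefore a
non-zero linear functional of the positive periodic function $dt/d\vt$. Choose
this function outside the finitely many kernels, and rescale it to have integral
$1$. The integrals in the statement are then non-zero, and their absolute values
are less than $\frac12$.
\end{proof}

For each large $N$ choose a function $e_t$ on $\Y$ with $e_t(p)=0$, such that
$|e_t|\leq1$ and $X_{de_t}$ has $C^1$-norm at most $1$. Let $\phi_N$ be the
time-one map of the vector field $V_t$ generated by $N\theta_t+de_t$. We take
$e_t$ generic, so that all periodic orbits of $\phi_N$ are non-degenerate. The
mapping torus of $\phi_N$ is
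$$
 Y=\Y,\qquad\om_Y=\om+(N\theta_t+de_t)\wedge dt,
$$
with the flow of $\bd_t+V_t$. On $D_2$ the equation of motion is
\begin{equation}
\label{eqn:ode}
 \dot z=N\,\overline{(z^n-u(t))}+X_{de_t}(z).
\end{equation}
Planar equations of this kind were studied by Srzednicki~\cite{Sr}. We say that
an orbit set is {\em canonical\/} if its homology class is $n[\{p\}\x S^1]$,
which is the class dual to $K|_Y$.

\begin{lem}
\label{lem:confine}
If $\e$ is small and $N$ is large, every canonical orbit set lies in
$D_2\x S^1$.
\end{lem}

\begin{proof}
The field $V_t/N$ is uniformly close to $X_\theta$. So outside $D_1$ we have
$\re\Theta(V_t)\geq\frac12|\Theta(V_t)|>0$. We claim that
$\int_\gamma\re\Theta>0$ for every closed orbit $\gamma$ whose projection to
$\Sg$ leaves $D_2$. This is clear if the projection misses $\overline D_1$.
Otherwise consider its maximal arcs outside $\overline D_1$ which leave $D_2$.
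Each crosses $D_2-D_1$ twice, so it contributes at least
$$
 \frac{(2\rho)^{n+1}-\rho^{n+1}}{n+1}\geq\frac{7\rho^{n+1}}{n+1}.
$$
Between two consecutive such arcs the orbit stays in $D_2$ and joins two points
of $\bd D_1$, so it contributes at least $-2\rho^{n+1}/(n+1)$. This proves the
claim.

Orbits inside $D_2$ contribute zero. The integral of $\re\Theta$ over a canonical
orbit set is zero, so it has no other orbits.
\end{proof}

We now fix $\e<\rho$ as in these two lemmas, and then $\vt$ and $\eta$. From here
on, $C$ denotes positive constants which may depend on these choices and on $k$.
They do not depend on $N$, on $e_t$, on the orbit sets, or on the integer $m$ and
the factorisation considered in section~\ref{sec:5}.

Let $\beta$ be a canonical orbit set. Its action is
$$
 \cA(\beta)=\int_\beta\Big(\tfrac12(x\,dy-y\,dx)+(N\im W_t+e_t)\,dt\Big).
$$
The integrand is a primitive of $\om_Y$ on $D_2\x S^1$ which vanishes along
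$\{p\}\x S^1$. Regard $Y$ as the positive boundary of $\Sg\x\DD$, where $\DD$ is
a disc, and let $Z_\beta$ be the unique relative class in $D_2\x\DD$ with
boundary $\beta$. Although $\om_Y$ does not extend to a closed form on
$\Sg\x\DD$, the numbers $I(Z_\beta)$, $\bc(Z_\beta)$ and $L(Z_\beta)$ are
defined.

\begin{prop}
\label{prop:orbits}
There is a constant $C_0$, depending only on $g$, such that for $N$ large every
canonical orbit set $\beta$ has the following properties.
\begin{enumerate}
\item $|I(Z_\beta)|+|\bc(Z_\beta)|\leq C$.
\item If $\dist(\cA(\beta),N\ZZ)\leq\eta N$, then
 $L(Z_\beta)\leq-\frac12k(n-1)+C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
{\em Step 1: the indices in terms of winding numbers.} Cutting $\beta$ at $t=0$
gives $n$ solutions $z_1,\ldots,z_n:[0,1]\to D_2$ of~\eqref{eqn:ode}, listed with
multiplicity. We call them strands. Two strands either coincide or never meet.
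If $z_a\neq z_b$, put $\xi_{ab}=z_a-z_b$. If $z_a=z_b$, and in particular if
$a=b$, let $\xi_{ab}$ be a non-zero solution of the linearised equation along
$z_a$. Let $2\pi w_{ab}$ be the change in the argument of $\xi_{ab}$ over
$[0,1]$.

Use the trivialisation $\tau$ given by $z$. Then $c_\tau(Z_\beta)=n$. The number
$Q_\tau(Z_\beta)$ is the linking number of $\beta$ with its translate by a small
constant, which is the sum of the $w_{ab}$ over the ordered pairs with
$z_a\neq z_b$. An orbit $\gamma$ of multiplicity $d$ contributes
$(d(d-1)+2d)\rot_\tau(\gamma)$ to the Conley--Zehnder sum, with an error at most
$d$. Moreover, $\rot_\tau(\gamma)$ differs by at most $1$ from the winding of any
non-zero linearised solution over one period, and the windings of two such
solutions over the same interval differ by at most $1$. Therefore
\begin{equation}
\label{eqn:wind}
 I(Z_\beta)\approx\sum_{a\neq b}w_{ab}+2\sum_aw_{aa},\qquad
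 \bc(Z_\beta)\approx\sum_aw_{aa},
\end{equation}
with errors bounded in terms of $n$ alone.

{\em Step 2: transits.} Along a strand $z$ we have
\begin{equation}
\label{eqn:lyap}
 \Big|\frac{d}{dt}W_t(z(t))-N|z^n-u|^2\Big|\leq C .
\end{equation}
Since $W_t$ is bounded on $D_2$, this gives
\begin{equation}
\label{eqn:L2}
 \int_0^1|z^n-u|^2\,dt\leq C/N .
\end{equation}
Put $q(z,z')=\sum_{i=0}^{n-1}z^i(z')^{n-1-i}$. Fix $\delta>0$ so small that the
closed discs $B_j(t)$ of radius $2\delta$ about the points $\zeta_j(t)$ are
disjoint, and that for $z\in B_j(t)$ and $z'\in B_l(t)$,
\begin{equation}
\label{eqn:sector}
 \Big|\frac{z-z'}{\zeta_j-\zeta_l}-1\Big|\leq\frac12\quad\text{if }j\neq l,
 \qquad
 \Big|\frac{q(z,z')}{n\zeta_j^{n-1}}-1\Big|\leq\frac12\quad\text{if }j=l.
\end{equation}
Let $d(t)=\min_j|z(t)-\zeta_j(t)|$. Then $d\leq C|z^n-u|$, and $d$ is
$CN$-Lipschitz. A {\em transit\/} of the strand is a component of
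$\{t\in[0,1]\mid d(t)>\delta\}$ on which $d$ takes a value at least $2\delta$.

By~\eqref{eqn:L2} the transits have total length at most $C/N$. For large $N$
each of them therefore has an endpoint where $d=\delta$, and so has length at
least $1/(CN)$. Hence there are at most $C$ transits, and over each of them
\begin{equation}
\label{eqn:jump}
 \int N|z^n-u|^2\,dt\geq1/C .
\end{equation}
Between transits the strand stays in one of the moving discs $B_j(t)$.

{\em Step 3: estimates for the winding numbers.} In all cases $\xi=\xi_{ab}$
satisfies
$$
 |\dot\xi-N\,\overline{q\,\xi}\,|\leq C|\xi|,\qquad q=q(z_a,z_b).
$$
Its angular speed is at most $CN$, so the transits of $z_a$ and $z_b$ contribute
at most $C$ to $|w_{ab}|$.

Consider an interval on which $z_a\in B_j(t)$ and $z_b\in B_l(t)$, and on which
$\vt$ increases by $2\pi s$. If $j\neq l$, then by~\eqref{eqn:sector} the winding
of $\xi$ is within $1$ of $s/n$. If $j=l$, put
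$\varphi=2\arg\xi+(n-1)\arg\zeta_j$. By~\eqref{eqn:sector},
$$
 \big|\dot\varphi+2N|q|\sin(\varphi+\varphi_0(t))\big|\leq C,
 \qquad|\varphi_0|\leq\pi/6,\qquad|q|\geq1/C .
$$
For large $N$, it follows that $\varphi$ cannot cross $\pi/2+2\pi\ZZ$ upwards or
$-\pi/2+2\pi\ZZ$ downwards. So $\varphi$ changes by at most $2\pi$, and the
winding of $\xi$ is within $1$ of $-s(n-1)/(2n)$.

Since there are at most $C$ such intervals, $|w_{ab}|\leq C$, and (a) follows
from~\eqref{eqn:wind}. If no strand has a transit, we can take the whole interval
$[0,1]$, with $s=k$. Then $w_{ab}\leq k/n+1$ for $a\neq b$, and
$w_{aa}\leq-k(n-1)/(2n)+1$. By~\eqref{eqn:wind},
$$
 L(Z_\beta)\leq k(n-1)-\tfrac32k(n-1)+C_0 ,
$$
with $C_0$ depending only on $n$. This is the inequality in (b).

{\em Step 4: the hypothesis of (b) excludes transits.} Suppose otherwise. Then
there is a sequence $N\to\infty$ of canonical orbit sets which satisfy the
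hypothesis and have a transit. Pass to a subsequence for which the number of
transits of each strand is constant, the transits converge to points, and the
discs visited between them have constant labels. By~\eqref{eqn:L2},
$W_t(z_a(t))$ converges in $L^1$ to $v_{j_a(t)}(\vt(t))$, for a step function
$j_a$. By~\eqref{eqn:lyap} the functions $\im W_t(z_a(t))$ are uniformly
Lipschitz, so $j_a$ can jump only where $\vt(t)\in T$. Hence
$$
 S_N(t)=\sum_aW_t(z_a(t))
$$
converges in $L^1$ to $G(\vt(t))$, for some $G\in\cG$.

By~\eqref{eqn:ode} and~\eqref{eqn:L2}, each strand has length at most $C\sqrt N$.
Therefore $\cA(\beta)/N$ converges to $\int_0^1\im G(\vt(t))\,dt$, and
lemma~\ref{lem:eta} forces $G=0$.

Now $\re S_N$ is a smooth function on the circle, since the strands close up as a
set with multiplicities. It tends to zero in $L^1$, and by~\eqref{eqn:lyap} its
derivative is at least $-C$. So it tends to zero uniformly. On the other hand,
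by~\eqref{eqn:lyap} and~\eqref{eqn:jump} it increases by at least $1/C-C/N$ across
a transit. This contradiction proves (b).
\end{proof}

\section{A filling of $\Y$}
\label{sec:4}

Put $r=\lceil\sqrt N\,\rceil$ and $t_j=j/r$. Let $f_j$ be the time $N/r$ map of
$X_{\theta_{t_j}}$. As $\theta_{t_j}$ is odd, $\iota f_j\iota=f_j^{-1}$. On
$[t_{j-1},t_j]$ the forms $N\theta_t+de_t$ and $N\theta_{t_j}$ differ by the
differential of $N(h_t-h_{t_j})+e_t$, a function bounded by $C\sqrt N$. Hence
\begin{equation}
\label{eqn:product}
 \phi_N=f_r\cdots f_1\,\psi_N,\qquad\psi_N\in\Ham(\Sg),\qquad
 \|\psi_N\|\leq C\sqrt N .
\end{equation}
We now build a fibration corresponding to this factorisation. It has to be
explicit, because we need to compute areas in it.

\begin{prop}
\label{prop:cap}
For $N$ large there is a fibration $(E_P,\Om)$ over a surface $P$ of genus $r$,
with positive boundary $Y$, such that
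\begin{enumerate}
\item $\curv(P)\leq C\sqrt N$.
\item If $Z$ is a relative class with boundary a canonical orbit set $\beta$, and
 the image of $Z$ in $H_2(E_P,Y)$ is dual to $K$, then
 $$
  \dist(\cA(\beta),N\ZZ)\leq|\Om(Z)|+|I(Z)|+C\sqrt N .
 $$
\end{enumerate}
\end{prop}

\begin{proof}
Let $P_0$ be the boundary connected sum of $r$ one-holed tori, with
$\bd P_0=\RR/\ZZ$. In the $j$-th torus choose a non-separating proper arc with
both ends in $(t_{j-1},t_j)$. These arcs are disjoint and independent in
$H_1(P_0,\bd P_0;\ZZ/2)$. So there is a double cover $\widetilde P_0\to P_0$,
trivialised over the boundary, in which the lifts of each arc join different
sheets. Consider the bundle $(\Sg\x\widetilde P_0)/(\ZZ/2)$, where $\ZZ/2$ acts
on $\Sg$ by $\iota$. We trivialise it over the boundary using the first sheet.

Thicken the arcs to disjoint bands, the two ends of the $j$-th band nearly
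filling $(t_{j-1},t_j)$. On one lift of this band take a $1$-form
$\lambda(y)\,dy$, where $y$ is the transverse coordinate and $\lambda$ is a bump
function. On the other lift take its negative. This defines a closed
anti-invariant form $\alpha_j$ on $\widetilde P_0$. The boundary orientation runs
in opposite $y$-directions at the two ends of the band, and the first sheet meets
different lifts at these two ends. So $\alpha_j$ has the same sign at both ends.
We can thus arrange that $\alpha_j=\mu_j(t)\,dt$ near the boundary, where
$\mu_j\geq0$ is supported in $(t_{j-1},t_j)$, $\int\mu_j=1/r$, and
$\mu=\sum\mu_j$ satisfies $\int|\mu-1|\leq N^{-2}$. The form
$$
 \Om=\om+N\sum_j\theta_{t_j}\wedge\alpha_j
$$
is closed and invariant, so it descends to the bundle over $P_0$. The $\alpha_j$
have disjoint supports, so $\Om^2=0$ and the fibration is flat.

Let $P$ be $P_0$ with a collar $[0,1]\x S^1$ attached. Let $\sigma(s)$ be a
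non-decreasing function equal to $0$ near $s=0$ and to $1$ near $s=1$, and put
$v(t)=\int_0^t(1-\mu)$. Over the collar define
\begin{gather*}
 \Om=\om+N\theta\wedge\big(\mu\,dt+d(\sigma v)\big)+d(H\,dt),\\
 H=(1-\sigma)N\sum_j\mu_jh_{t_j}+\sigma(Nh_t+e_t).
\end{gather*}
This agrees with the previous form near $s=0$ and with $\om_Y$ near $s=1$. The
coefficient of its horizontal part is bounded by
$|\bd_sH|+N|\sigma'v\,\theta(X_{dH})|$, where $dH$ is the fibrewise
differential. The first term contributes at most $CN/r+C$ to $\curv(P)$. The
second contributes at most $CN^2\max|v|\leq C$. This proves (a).

For (b), let $\Gamma\subset E_P$ be the section defined by $p$. The form $\Om$
vanishes on $\Gamma$. The form $\Theta$ defines a section of the vertical
cotangent bundle twisted by a flat line bundle from $P$, and this section
vanishes exactly along $\Gamma$, to order $n$. As $H^2(P;\ZZ)=0$, the class $K$
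is dual to $n[\Gamma]$.

The discs $D_2$ form a disc bundle around $\Gamma$ with structure group
$\{\pm1\}$. Its relative Euler number is zero, so it is isomorphic to $D_2\x P$
by an isomorphism extending the trivialisation on the boundary. Let $Z^0$ be the
relative class in this disc bundle with boundary $\beta$. It is the sum of
$n\Gamma$ and a chain in $D_2\x S^1$, so $\Om(Z^0)=\cA(\beta)$ by Stokes' theorem.
Also $Q_\tau(Z^0)=Q_\tau(Z_\beta)$ and $c_\tau(Z^0)=n\chi(P)$, which gives
$I(Z^0)=I(Z_\beta)-2nr$.

The class $A=Z-Z^0\in H_2(E_P)$ maps to zero in $H_2(E_P,Y)$, so it comes from
$Y$. Write $A=dF+\gamma\x S^1$, with $d\in\ZZ$ and $\gamma\in H_1(\Sg;\ZZ)$. Then
$A^2=0$ and $Z^0\cdot A=K\cdot A=nd$. By~\eqref{eqn:ambig},
$$
 I(Z)=I(Z_\beta)-2nr+nd .
$$
Proposition~\ref{prop:orbits}(a) now gives $|d|\leq|I(Z)|+C\sqrt N$. Finally, the
periods of $\theta$ are integers, so $\Om(Z)-\cA(\beta)-d\in N\ZZ$. This
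proves~(b).
\end{proof}

\section{Canonical curves of $4$-manifolds split along $\Y$}
\label{sec:5}

A diffeomorphism of a small disc may have arbitrarily large Hofer norm, so
\eqref{eqn:area} is of no use for the corresponding part of a fibration. The next
lemma takes its place. It is a geometric form of the displacement argument behind
the Calabi property of spectral invariants~\cite{Os}~\cite{EP}.

\begin{lem}
\label{lem:disc}
Let $D$ be a small disc and let $\psi\in\Ham(D)$. There exist $f\in\Symp(\Sg)$
and a fibration over a cylinder, with holonomies $f$ and $f\psi$ at the two ends,
with the following property. For each orientation of the cylinder there is a
fibred $J$ such that $\Om$ has non-negative integral over every current of degree
$n$ above the cylinder.
\end{lem}

\begin{proof}
The area of $D$ is less than $1/(n+1)$, so there is $f\in\Symp(\Sg)$ for which
$D,f(D),\ldots,f^n(D)$ are disjoint. Generate $\psi$ by a Hamiltonian $H_t$
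supported in $D$ and vanishing for $t$ near $0$ and $1$. Regard $H$ as a function
on the mapping torus $(Y_f,\om_f)$ of $f$. For $\sigma\in[0,1]$, the return map
of $\bd_t+\sigma X_{dH_t}$ is $f\psi_\sigma$, with $\psi_\sigma$ supported in
$D$. Its $j$-th iterate sends $D$ to $f^j(D)$ for $1\leq j\leq n$. So no closed
orbit of period at most $n$ meets the support of $H$.

Fix a complex structure on the vertical bundle of $Y_f$, compatible with $\om$.
There is $\delta>0$ such that, for all $\sigma\in[0,1]$ and $1\leq d\leq n$,
\begin{equation}
\label{eqn:gap}
 \int_0^d|\bd_tx-\sigma X_{dH_t}(x)|^2\,dt\geq\delta
\end{equation}
for every loop $t\mapsto(t,x(t))$ of degree $d$ in $Y_f$ which meets the support
of $H$. Otherwise the Arzel\`a--Ascoli theorem would produce one of the closed
orbits just excluded.

On $[0,\ell]\x Y_f$ take $\Om=\om_f+d(\sigma(s)H\,dt)$, where $\sigma$ goes from
$0$ to $1$, is constant near the ends and satisfies $0\leq\sigma'\leq2/\ell$. Use
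the fixed vertical complex structure, and the complex coordinate $\pm s+it$ on
the base. On a local branch $x(s,t)$ of a holomorphic curve, the density of $\Om$
is
$$
 |\bd_tx-\sigma(s)X_{dH_t}(x)|^2\pm\sigma'(s)H_t(x).
$$
For almost every $s$, the part of the current over $\{s\}\x S^1$ is a union of
loops of degree at most $n$. If such a loop misses the support of $H$, the
integral of the density along it is non-negative. If it meets the support, the
integral is at least $\delta-2n\max|H|/\ell$ by~\eqref{eqn:gap}, and this is
positive for large $\ell$. Fibre components contribute positively.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:length}]
Choose $k$ so that
\begin{equation}
\label{eqn:k}
 \tfrac12k(n-1)>35n+3n^2+C_0+1 .
\end{equation}
Let $N$ be large, put $R=N^{3/4}$, and suppose that $\phi_N^m=s_1\cdots s_{5m}$
with $s_j\in\cS_R$.

{\em Step 1: a closed $4$-manifold.} Every $s\in\cS_R$ is the boundary holonomy
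of a fibration over a one-holed torus. If $s$ is a commutator, we take a flat
fibration. In the other two cases we take a cylinder with holonomies $f$ and
$fs^{\pm1}$, and glue both its ends to a flat fibration over a pair of pants. If
$s$ belongs to the group of a small disc, the cylinder is that of
lemma~\ref{lem:disc}. If $\|s\|<R$, we take $f=1$ and
$\Om=\om+d(\sigma H\,dt)$, where $\sigma$ is a monotone cut-off function and
$\int\max|H_t|\,dt<R$. This cylinder has $\curv<R$.

The relation $\phi_N^{-m}s_1\cdots s_{5m}=1$ defines a flat fibration over a
sphere with $6m$ holes. Close up the holes corresponding to the $s_j$ with the
pieces just described. We get a fibration $E_B$ over a surface $B$ of genus $5m$,
whose boundary consists of $m$ negative copies of $Y$. Gluing in $m$ copies of
$E_P$ gives a fibration $(X,\Om)$ over a closed surface of genus $h=5m+rm$.

Choose a fibred $J$ which is translation invariant and generic near the $m$
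copies of $Y$, and which is as in lemma~\ref{lem:disc} over the cylinders of that
lemma. Perturb $\Om$ over a disc in each of the $m+1$ pieces, away from those
cylinders, so that $J$ becomes generic on the completion of each piece. We may
assume that this adds at most $1$ to the curvature of each piece.

{\em Step 2: the total area.} By theorem~\ref{thm:taubes}, the class $K$ is
represented by a current, which has degree $n$. Using~\eqref{eqn:area},
proposition~\ref{prop:cap}(a) and lemma~\ref{lem:disc}, we get
$K\cdot[\Om]\geq-CmR$.

Let $X'$ be the same fibration with the orientation of the base reversed, and let
$K'$ be its canonical class. The same argument gives $K'\cdot[\Om]\geq-CmR$ on
$X'$. If $K_v$ is the first Chern class of the vertical cotangent bundle, these
two intersection numbers are $\pm\langle K_v\cup[\Om],[X]\rangle+2h-2$. Their sum
is $4h-4\leq CmR$, and so
\begin{equation}
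\label{eqn:total}
 K\cdot[\Om]\leq CmR .
\end{equation}

{\em Step 3: stretching the necks.} Keep $N$, $m$ and the factorisation fixed.
Insert a neck $[-\ell,\ell]\x Y$ at each copy of $Y$, and let
$\cC_\ell=\sum d_aC_a$ be a current representing $K$. Since $X$ is aspherical,
the genus $g_a$ of $C_a$ is positive. Positivity of intersections and the
adjunction inequality give
$$
 K\cdot C_a\geq d_aC_a^2,\qquad K\cdot C_a+C_a^2\geq2g_a-2\geq0 .
$$
Hence $K\cdot C_a\geq\max(0,C_a^2)$. As $K^2=\sum d_a\,K\cdot C_a$, the genera
$g_a$ and the number of fibres in $\cC_\ell$ are bounded independently of $\ell$.
There are at most $n$ other components, counted with multiplicity. Their energy
is bounded, because $K\cdot[\Om]$ and the degree are fixed.

Let $\ell\to\infty$ and apply the compactness theorem~\cite[theorem 10.3]{BEHWZ}
to these components. Along a subsequence we obtain a current in the completion of
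$E_B$, a current in the completion of each copy of $E_P$, and a finite sequence
of currents in $\RR\x Y$ for each neck. We add the fibres of $\cC_\ell$ to the
first of these. All the currents have degree $n$, their ends match, and their
classes add up to $K$.

Let $Z_B$ be the class of the current in $E_B$ and let $\beta_1,\ldots,\beta_m$
be its ends. These are dual to $K|_Y$, so they are canonical orbit sets. Let
$Z_i$ be the total class of the currents in the $i$-th neck and the $i$-th
filling. It is a relative class in $E_P$ with boundary $\beta_i$, and it is dual
to $K$.

{\em Step 4: most ends follow the saddles.} We have
$I(Z_B)+\sum I(Z_i)=I(K)=0$, and by corollary~\ref{cor:index} each of these $m+1$
terms is at least $-n^2$. Therefore
\begin{equation}
\label{eqn:I}
 I(Z_B)\leq n^2m,\qquad\sum_i|I(Z_i)|\leq3n^2m .
\end{equation}
Likewise $\Om(Z_B)+\sum\Om(Z_i)=K\cdot[\Om]$. As in step 2, we have
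$\Om(Z_B)\geq-CmR$ and $\Om(Z_i)\geq-C\sqrt N$. So~\eqref{eqn:total} gives
$\sum|\Om(Z_i)|\leq CmR$. By proposition~\ref{prop:cap}(b),
$$
 \sum_i\dist(\cA(\beta_i),N\ZZ)\leq CmR .
$$
Hence at most $CmR/(\eta N)\leq CmN^{-1/4}$ of the $\beta_i$ fail the hypothesis
of proposition~\ref{prop:orbits}(b). We apply part (a) of that proposition to
these, and part (b) to the others. This gives
\begin{equation}
\label{eqn:L}
 \sum_iL(Z_{\beta_i})\leq m\big(-\tfrac12k(n-1)+C_0+CN^{-1/4}\big).
\end{equation}

{\em Step 5: comparison with the trivial filling.} Let $\widehat X$ be obtained
from $E_B$ by gluing in $m$ copies of $\Sg\x\DD$. It is an oriented $\Sg$-bundle
over a closed surface of genus $5m$. By~\eqref{eqn:K2}, its canonical class
satisfies $\widehat K^2\leq35nm$. Consider the closed class
$$
 \widehat Z=Z_B+\sum_iZ_{\beta_i}.
$$
Both $\widehat Z$ and $\widehat K$ restrict to the canonical class of $E_B$. So
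their difference comes from the groups $H_2(\Sg\x\DD)$, and is a multiple of $F$.
Thus
$$
 L(\widehat Z)=\widehat Z^2-2\widehat K\cdot\widehat Z
 =(\widehat Z-\widehat K)^2-\widehat K^2=-\widehat K^2\geq-35nm .
$$
On the other hand, corollary~\ref{cor:index} and~\eqref{eqn:I} give
$$
 L(Z_B)\leq\tfrac32I(Z_B)+n^2\leq3n^2m .
$$
Since $L(\widehat Z)=L(Z_B)+\sum L(Z_{\beta_i})$, we deduce from~\eqref{eqn:L}
that
$$
 \tfrac12k(n-1)\leq35n+3n^2+C_0+CN^{-1/4}.
$$
The constant $C$ does not depend on $m$ or on the factorisation, so for large $N$
this contradicts~\eqref{eqn:k}.
\end{proof}

\section{Continuous quasimorphisms}
\label{sec:6}

We shall use the following form of Bavard duality~\cite{Ba}, with constants that
are not optimal.

\begin{lem}
\label{lem:bavard}
Let $G$ be a group and let $\cS\subset G$ be a subset which is closed under
inversion and contains all commutators. Let $\phi\in G$, and suppose that for no
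$m\geq1$ is $\phi^m$ a product of $5m$ elements of $\cS$. Then there is a
homogeneous quasimorphism $\nu$ on $G$, of defect at most $4$, with $|\nu|\leq2$
on $\cS$ and $\nu(\phi)\geq2$.
\end{lem}

\begin{proof}
In the real vector space with basis $\{[x]\}_{x\in G}$, let $M$ be the set of all
vectors $[x]+[y]-[xy]$, with $x,y\in G$, and $[s]$, with $s\in\cS$. We claim that
$[\phi]$ is not a linear combination of elements of $M$ whose coefficients have
absolute values adding up to less than $3$.

If it were, we could take the coefficients rational. Clearing denominators,
$$
 m[\phi]=\sum_{i=1}^a\pm([x_i]+[y_i]-[x_iy_i])+\sum_{j=1}^b\pm[s_j],
 \qquad a+b<3m .
$$
In the free group on the symbols $[x]$, consider the word
$$
 [\phi]^m\prod_i\big([x_i][y_i][x_iy_i]^{-1}\big)^{\mp1}\prod_j[s_j]^{\mp1}.
$$
It has length $m+3a+b$, and every symbol has exponent sum zero. The identity
$xUx^{-1}V=(xUx^{-1}U^{-1})UV$ shortens such a word by two letters at the cost of
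one commutator. So the word is a product of at most $(m+3a+b)/2$ commutators. Its
image in $G$ is $\phi^m\prod s_j^{\mp1}$. Hence $\phi^m$ is a product of at most
$(m+3a+3b)/2<5m$ elements of $\cS$. As $1\in\cS$, this contradicts the
hypothesis.

By the claim and the Hahn--Banach theorem, there is a linear functional $\lambda$
with $|\lambda|\leq1$ on $M$ and $\lambda([\phi])\geq3$. The function
$x\mapsto\lambda([x])$ has defect at most $1$. Its homogenisation
$\nu(x)=\lim\lambda([x^j])/j$ differs from it by at most $1$, and so has the
required properties.
\end{proof}

\begin{prop}
\label{prop:nu}
For all large $N$ there is $\nu_N\in\cQ$ with $\nu_N(\phi_N)\geq2$, for which one
may take $\Lambda=6N^{-3/4}$ in definition~\ref{def:Q}.
\end{prop}

\begin{proof}
By theorem~\ref{thm:length}, lemma~\ref{lem:bavard} applies to $G=\Symp(\Sg)$,
$\cS=\cS_R$ and $\phi=\phi_N$, with $R=N^{3/4}$. Let $\nu_N$ be the resulting
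quasimorphism. For a small disc $D$, it is bounded on the group $\Ham(D)$, so it
vanishes there.

Let $\psi\in\Ham(\Sg)$ and $f\in\Symp(\Sg)$. The element $(\psi f)^jf^{-j}$ is a
product of $j$ conjugates of $\psi$, so its Hofer norm is at most $j\|\psi\|$.
Subdividing a Hamiltonian path, we write it as a product of at most
$j\|\psi\|/R+1$ elements of norm less than $R$. Multiplication by one of these
changes $\nu_N$ by at most $6$. Therefore
$$
 j\,|\nu_N(\psi f)-\nu_N(f)|\leq6\,(j\|\psi\|/R+1).
$$
Divide by $j$ and let $j\to\infty$.
\end{proof}

Since $\iota$ acts as $-1$ on $H^1(\Sg;\RR)$, we can represent each class $a$ by
an odd closed form depending linearly on $a$. Let $\tau_a$ be the time-one map of
its flow. It has flux $a$ and is conjugate by $\iota$ to its inverse. So for any
$\nu\in\cQ$ we have $\nu(\tau_a)=0$. If $f\in\Symp_0(\Sg)$ has flux $a$, it
follows that
\begin{equation}
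\label{eqn:flux}
 f\tau_a^{-1}\in\Ham(\Sg),\qquad
 |\nu(f)-\nu(f\tau_a^{-1})|\leq\text{defect of }\nu .
\end{equation}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By~\cite[theorem 1.7]{EPP}, a homogeneous quasimorphism on $\Ham(\Sg)$ is
$C^0$-continuous if and only if it vanishes on $\Ham(D)$ for all discs $D$ of
area less than some positive constant. This proves the continuity.

Let $\cQ_0$ be the space of restrictions of elements of $\cQ$ to $\Symp_0(\Sg)$.
If $\nu\in\cQ$ vanishes on $\Ham(\Sg)$, then by~\eqref{eqn:flux} it is bounded on
$\Symp_0(\Sg)$, and hence zero there. So the restriction from $\cQ_0$ to
$\Ham(\Sg)$ is injective, and
$$
 \Lambda(\nu)=\sup_{1\neq\psi\in\Ham(\Sg)}\frac{|\nu(\psi)|}{\|\psi\|}
$$
is a norm on $\cQ_0$.

Suppose that $\cQ_0$ is finite dimensional. The defect $\Delta(\nu)$ on
$\Symp_0(\Sg)$ is a seminorm on $\cQ_0$, so $\Delta\leq C_1\Lambda$ for some
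constant $C_1$. The maps $f_j$ in~\eqref{eqn:product} are conjugate in
$\Symp(\Sg)$ to their inverses, so $\nu_N(f_j)=0$. Using~\eqref{eqn:product} and
proposition~\ref{prop:nu}, we obtain
$$
 2\leq\nu_N(\phi_N)\leq r\,\Delta(\nu_N)+\Lambda(\nu_N)\|\psi_N\|
 \leq6N^{-3/4}\big(C_1r+C\sqrt N\big).
$$
Since $r=\lceil\sqrt N\,\rceil$, the right hand side tends to zero as
$N\to\infty$. So $\cQ_0$ is infinite dimensional.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:homeo}]
Let $\nu\in\cQ$. An element $f\in\Symp(\Sg)$ which is $C^0$-close to the identity
lies in $\Symp_0(\Sg)$. Its flux $a$ is small, because the flux is dual to the
mass flow homomorphism, which is $C^0$-continuous~\cite{Fa}. Then $f\tau_a^{-1}$
is also close to the identity. By~\eqref{eqn:flux} and theorem~\ref{thm:main},
$\nu$ is bounded on a $C^0$-neighbourhood of the identity in $\Symp(\Sg)$.

A homogeneous quasimorphism which is bounded near the identity is continuous, and
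a continuous one on a dense subgroup of a topological group extends to a
continuous homogeneous quasimorphism on the whole group~\cite[section 1]{EPP}.
Finally, $\Symp(\Sg)$ is dense in the group of homeomorphisms preserving area and
orientation~\cite{Oh}~\cite{Si}. The result now follows from
theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:length}]
By theorem~\ref{thm:main} there are $\nu\in\cQ$ and $\psi\in\Ham(\Sg)$ with
$\nu(\psi)=1$. Let $\Delta$ be the defect of $\nu$ and let $\Lambda$ be its
Lipschitz constant. Then $|\nu|\leq\Delta$ on commutators, and $\nu=0$ on the
groups of small discs. After a conjugation we may assume that the factor of Hofer
norm $R$ comes first. Hence
$$
 m=\nu(\psi^m)\leq2\Delta\,l_1+\Delta\,l_2+\Lambda R,
$$
and we may take $\delta=1/\max(2\Delta,\Lambda)$.
\end{proof}

\end{document}
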